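\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{MainLemma}{Main Lemma}
\newcommand{\repname}{}
\newtheorem*{repinner}{\repname}
\newenvironment{restate}[1]{\renewcommand{\repname}{#1}\begin{repinner}}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Reed's bound for online list coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reed conjectured that $\chi\le\lceil\frac12(\Delta+1+\omega)\rceil$. We prove bounds of this
kind for online list coloring by playing maximum independent sets. Every graph with no induced
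$K_{2,\dots,2}$ of order linear in $\Delta$ satisfies
$\chi_{OL}\le\frac12(\Delta+\omega)+o(\Delta)$. In particular, graphs with $\omega=o(\Delta)$ are
online $(\frac12+o(1))\Delta$-choosable. Both bounds are asymptotically sharp. For arbitrary
graphs the first bound holds with cliques replaced by near-cliques, and in terms of $\omega$ itself
we prove $\chi_{OL}\le(1-\frac1{2e})\Delta+\frac1{2e}\omega+o(\Delta)$. We close with an
application to the number of edges in online list-critical graphs.
\end{abstract}

\section{Introduction}

In \cite{KR}, Kierstead and Rabern turned a single independent set that meets many edges into a
reducible configuration for online list coloring. This gave them Brooks-type theorems and a saving
of about $\frac14\log_2\Delta$ colors on triangle-free graphs. Our Main Lemma uses a new maximum
independent set in every round of the game, and it saves a number of colors linear in $\Delta$. We
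need some definitions to state it.

All graphs are finite and simple. For $G=(V,E)$ we write $|G|:=|V|$, $\|G\|:=|E|$ and
$N[v]:=N(v)\cup\{v\}$. The size of a largest clique containing $v$ is $\omega(v)$. For a function
$c$ on $V$ and $B\subseteq V$, put $c(B):=\sum_{v\in B}c(v)$. The complete multipartite graph with
$t$ parts of size two is $K_{2*t}$. Asymptotic notation refers to $\Delta\to\infty$ and is uniform
in $|G|$.

Online list coloring, due to Schauz \cite{Schauz} and Zhu \cite{Zhu}, is the following game. In
each round Lister \emph{presents} a nonempty set $S$ of uncolored vertices, and Painter colors an
independent subset of $S$. The graph is \emph{online $f$-choosable} if Painter can ensure that each
vertex $v$ is colored no later than the $f(v)$-th round in which it is presented. The least $k$ for
which this holds with $f\equiv k$ is $\chi_{OL}(G)$. Lister may reveal a list assignment one color
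at a time, so $\chi\le\chi_\ell\le\chi_{OL}\le\Delta+1$.

Our strategies for Painter all have the same form. Fix a \emph{threshold} $C$ and \emph{initial
capitals} $c_0\colon V\to(0,C)$. Each vertex $v$ has a capital $c(v)$, starting at $c_0(v)$, and $v$
is \emph{urgent} if $c(v)\ge C$. When $S$ is presented, Painter does the following.
\begin{enumerate}
\item She takes a maximal independent set $I_0$ of urgent vertices of $S$. Let $G_0$ be the graph
induced by the non-urgent vertices of $S$ that have no neighbor in $I_0$.
\item She gives each $u\in V(G_0)$ a \emph{priority} $\mu(u)>0$, and a \emph{bet} $a(u,w)\ge0$ on
each of its neighbors $w$ in $G_0$.
\item She chooses a maximum independent set $I$ of $G_0$ and colors $I_0\cup I$.
\item The vertices of $I$ get capital $0$. If $u\in V(G_0)$ has exactly one neighbor $w$ in $I$, we
say that $u$ is \emph{singled} by $w$, and $c(u)$ is multiplied by $1+a(u,w)$. No other capital
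changes. In particular, an urgent vertex keeps its capital even after it is colored.
\end{enumerate}
The bets in a round are \emph{$(\delta,M)$-fair} if they are all at most $M/\Delta$ and
\[
\sum_{w\in K}a(u,w)\mu(w)\le(1-\delta)\mu(u)
\quad\text{for every $u\in V(G_0)$ and every clique $K\subseteq N_{G_0}(u)$.}
\]
The priorities and bets may depend in any way on the play so far.

\begin{MainLemma}
For all $\delta\in(0,1)$ and $M>0$ there is $\gamma>0$ such that the following holds for large
$\Delta$. Let $\Delta(G)\le\Delta$ and $C\le M$. For each $v\in V$ let $\B_v$ be a family of at
most $e^{\gamma\Delta}$ subsets of $N[v]$. Then Painter can choose the sets $I$ so that, for as long
as all bets are $(\delta,M)$-fair,
\begin{enumerate}
\item[\rm(a)] $c(B)\le c_0(B)+\delta\Delta$ for every $v\in V$ and $B\in\B_v$; and
\item[\rm(b)] a vertex $v$ that has been singled $s(v)$ times has been presented without being
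colored at most
\[
\frac12\left(d(v)+s(v)+\frac{c_0(N(v))+\delta\Delta}{C}\right)\text{ times.}
\]
\end{enumerate}
\end{MainLemma}

Here is a first application, with constant bets. Let $\delta<\frac12$, put
$b:=\max\{\omega,\delta\Delta\}$, and suppose $b<\Delta$. Take $c_0\equiv1$, $\mu\equiv1$,
$C:=\Delta/b$ and $a\equiv(1-\delta)/b$. These bets are $(\delta,1/\delta)$-fair. Urgent vertices are
never singled, so $(1+a)^{s(v)-1}<C$, and hence $s(v)\le b\ln(\Delta/b)+O(\delta\Delta)$. By (b),
$\chi_{OL}\le\frac12(\Delta+b\ln(e\Delta/b))+O(\delta\Delta)$. Letting $\delta$ tend to $0$ gives
\begin{equation}\label{eq:log}
\chi_{OL}\le\frac\Delta2+\frac\omega2\ln\frac{e\Delta}{\omega}+o(\Delta)
\end{equation}
for every graph, the case $\omega\ge\Delta$ being trivial.

Reed \cite{Reed} conjectured that $\chi\le\lceil\frac12(\Delta+1+\omega)\rceil$, and proved that
$\chi\le\lceil(1-\eps)(\Delta+1)+\eps\omega\rceil$ for some $\eps>0$. For large $\Delta$, Hurley, de
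Joannis de Verclos and Kang \cite{HJK} obtained $\eps=0.119$, and Delcourt and Postle \cite{DP}
announced $\eps=\frac1{13}$ for list coloring. Davies, Kang, Pirot and Sereni \cite{DKPS} proved the
conjecture for large $\Delta$ when $\omega\le\Delta^c$ with $c<\frac1{100}$. Kelly and Postle
\cite{KP} conjectured a local version, namely that lists of size
$\lceil\frac12(d(v)+1+\omega(v))\rceil$ always suffice. The proofs of these bounds apply the Local
Lemma with all lists known in advance, and the bounds in the literature on the online game are much
weaker. Besides the triangle-free bound of \cite{KR}, Bernshteyn and Lee \cite{BL} saved
$\Omega(\sqrt\Delta)$ colors for graphs of girth at least five or bounded chromatic number, and
Bradshaw and Zeng \cite{BZ} proved $\chi_{OL}\le(1-\frac1{4\chi+1})\Delta+2$.

Better bets remove the logarithm from \eqref{eq:log}, provided that we slightly relax the notion of a
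clique.

\begin{defn}
An \emph{$r$-near-clique} is a set $B$ of vertices such that $|B\sm N[u]|\le r$ for all $u\in B$. The
size of a largest $r$-near-clique containing $v$ is $\omega_r(v)$.
\end{defn}

\begin{restate}{Theorem \ref{thm:near}}
For every $\eps>0$ there is $r$ such that, for large $\Delta$, every graph with maximum degree at
most $\Delta$ is online $f$-choosable whenever $f(v)\ge\frac12(d(v)+\omega_r(v))+\eps\Delta$ for
all $v$.
\end{restate}

The constant $r$ does not depend on $\Delta$. As a result, only one induced subgraph can make
$\omega_r$ much larger than $\omega$. In its absence we get the asymptotic form of the conjectures of
Reed and of Kelly and Postle, and we get it online.

\begin{restate}{Theorem \ref{thm:reed}}
For every $\eps>0$ there is $\gamma>0$ such that the following holds for large $\Delta$. If
$\Delta(G)\le\Delta$ and $G$ has no induced $K_{2*\lfloor\gamma\Delta\rfloor}$, then $G$ is online
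$f$-choosable whenever $f(v)\ge\frac12(d(v)+\omega(v))+\eps\Delta$ for all $v$.
\end{restate}

So $\chi_{OL}\le\frac12(\Delta+\omega)+o(\Delta)$ in every hereditary class that omits some
$K_{2*t}$, and also for graphs in which each vertex lies in $2^{o(\Delta)}$ maximal cliques. This is
sharp. Replacing each vertex of $C_5$ by $K_t$ gives a graph with no induced $K_{2*2}$ and with
$\Delta=3t-1$, $\omega=2t$ and $\chi\ge\frac52t$. The hypothesis is automatic when cliques are small.

\begin{restate}{Corollary \ref{cor:small}}
For every $\eps>0$ there is $\gamma>0$ such that, for large $\Delta$, every graph with maximum degree
at most $\Delta$ and $\omega\le\gamma\Delta$ is online $f$-choosable whenever
$f(v)\ge\frac12d(v)+\eps\Delta$ for all $v$.
\end{restate}

The constant $\frac12$ is best possible even for ordinary coloring. There are triangle-free graphs on
$n$ vertices with independence number $o(n)$ \cite{Erdos}, and their complements have
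$\omega=o(\Delta)$ and $\chi\ge n/2$.

We do not prove Reed's bound for graphs that contain a large induced $K_{2*t}$. For these we have
\eqref{eq:log}, Theorem \ref{thm:near} and the following bound, in which $\frac1{2e}=0.183\ldots$.

\begin{restate}{Theorem \ref{thm:all}}
Every graph satisfies $\chi_{OL}\le\left(1-\frac1{2e}\right)\Delta+\frac1{2e}\,\omega+o(\Delta)$.
\end{restate}

The proofs draw on several older ideas. The vertices singled by one vertex of a maximum independent
set form a clique. This fact underlies Fajtlowicz's bound on the independence number
\cite{Fajtlowicz} and, applied to a random maximum independent set, the fractional version of Reed's
conjecture \cite[Chapter 21]{MR}. Raising the weights of survivors to pay for the weights that are set
to zero goes back to Johansson (see \cite[Chapter 13]{MR}). Painter maintains a potential in the
manner of Erd\H{o}s and Selfridge \cite{ES}. Ours is built from Shearer's polynomial
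\cite{Shearer,SS}, which is why the bounds do not depend on $|G|$.

The last section shows that online $k$-list-critical graphs with $\omega=o(k)$ have average degree at
least $(\frac43-o(1))k$.

\section{Proving the Main Lemma}

Let $H$ be a graph on $V$ and let $y=(y_v)_{v\in V}$ be nonnegative. For $W\subseteq V$ put
\[
Z(W)=Z_y(W):=\sum_{J}\ \prod_{v\in J}(-y_v),
\]
where $J$ runs over the subsets of $W$ that are independent in $H$. Then $Z(\emptyset)=1$, and
\[
Z(W)=Z(W-v)-y_vZ(W\sm N_H[v])\quad\text{for }v\in W.
\]
Call $y$ \emph{safe on $U$} if $Z(W)>0$ for all $W\subseteq U$, and \emph{safe} if it is safe on $V$.
If $y$ is safe, then $y_v<1$ for all $v$. The next lemma is the induction in Shearer's proof of the
Local Lemma.

\begin{lem}[Shearer \cite{Shearer}]\label{lem:shearer}
Let $y$ be safe on $U$, and let $F$ be a real function on the subsets of $U$ such that
\begin{equation}\label{eq:rec}
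F(W)\ge F(W-v)-y_vF(W\sm N_H[v])\quad\text{whenever }v\in W\subseteq U.
\end{equation}
Then $F(W)/Z(W)$ is nondecreasing under inclusion.
\end{lem}
\begin{proof}
Argue by induction on $|W|$. For $v\in W$ put $q:=F(W-v)/Z(W-v)$. By induction,
$F(W\sm N_H[v])\le qZ(W\sm N_H[v])$. So \eqref{eq:rec} gives $F(W)\ge qZ(W)$.
\end{proof}

To use the Local Lemma in a game, we need a form of it whose conclusion can serve as the hypothesis
for the next round.

\begin{lem}\label{lem:safe}
Suppose $\Delta(H)\le D$, where $D\ge1$.
\begin{enumerate}
\item[\rm(1)] If $y_v\le\frac1{4D}$ for all $v$, then $y$ is safe.
\item[\rm(2)] Let $y$ be safe, and let $y'$ be a random nonnegative vector on a finite probability
space such that $\E\bigl(y'_v\mid (y'_u)_{u\notin N_H[v]}\bigr)\le y_v$ for all $v$. Then $y'$ is
safe with positive probability.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we show by induction on $|W|$ that $Z(W)\ge(1-\frac1{2D})Z(W-v)>0$. The induction hypothesis
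gives $Z(W\sm N_H[v])\le(1-\frac1{2D})^{-D}Z(W-v)\le2Z(W-v)$, and the recurrence finishes the step.

For (2), first let $y$ be any nonnegative vector. We claim that if $y$ is safe on $W-v$ and $Z(W)>0$,
then $y$ is safe on $W$. Let $v\in W'\subseteq W$. The function $F(X):=Z(X\cap W')$ is positive and
satisfies \eqref{eq:rec} on $U:=W-v$. With $q:=F(W-v)/Z(W-v)>0$, Lemma \ref{lem:shearer} gives
\[
Z(W')=F(W-v)-y_vF(W\sm N_H[v])\ge qZ(W)>0,
\]
as claimed.

Put $Z^+_y(W):=Z_y(W)$ if $y$ is safe on $W$, and $Z^+_y(W):=0$ otherwise. For $v\in W$ we have
\begin{equation}\label{eq:plus}
Z^+_y(W)\ge Z^+_y(W-v)-y_vZ^+_y(W\sm N_H[v]).
\end{equation}
Indeed, if $y$ is not safe on $W-v$, then the right side is at most $0$. Otherwise the right side is
$Z_y(W)$, and by the claim the left side is $\max\{Z_y(W),0\}$.

Now let $y$ and $y'$ be as in (2), and put $F(W):=\E\,Z^+_{y'}(W)$. Apply \eqref{eq:plus} to $y'$ and
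take expectations. Since $Z^+_{y'}(W\sm N_H[v])$ is a nonnegative function of
$(y'_u)_{u\notin N_H[v]}$, we find that $F$ satisfies \eqref{eq:rec} for $y$ with $U=V$. As
$F(\emptyset)=1$, Lemma \ref{lem:shearer} gives $F(V)\ge Z_y(V)>0$. So some outcome $y'$ is safe.
\end{proof}

Next we analyze one round. Assume the hypotheses of the Main Lemma, and put
$\lambda:=\delta/(M+2M^2)$. Suppose that $G_0$, the priorities and $(\delta,M)$-fair bets have been
fixed. Choose a maximum independent set $I$ of $G_0$ at random, with probability proportional to
$\prod_{u\in I}\mu(u)$. Let $c$ and $c'$ be the capitals before and after the round. We bound
exponential moments by a switching, in the spirit of Chatterjee's use of exchangeable pairs
\cite{Chatterjee}.

\begin{lem}\label{lem:round}
Let $B\subseteq N[v]$, and let $R$ be the set of vertices at distance more than two from $v$ in $G$.
Then $\E\bigl(e^{\lambda(c'(B)-c(B))}\mid I\cap R\bigr)\le1$.
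\end{lem}
\begin{proof}
Condition on $I\cap R$ throughout. For $u\in V(G_0)$, put $g_u(I):=a(u,w)$ if $u$ is singled by $w$,
and $g_u(I):=0$ if $u$ is not singled. Then
\[
X(I):=\lambda(c'(B)-c(B))=\lambda\sum_{u\in B\cap V(G_0)}c(u)\bigl(g_u(I)-\one_{u\in I}\bigr).
\]
Vertices of $G_0$ have capital less than $M$, so $\sum_uc(u)g_u(I)$ always lies in $[0,2M^2]$.
Exchanging one vertex of $I$ for another changes $\sum_uc(u)\one_{u\in I}$ by at most $M$. Hence such
an exchange changes $X$ by at most $\delta$.

Fix $u\in B\cap V(G_0)$. When $u\in I$, let $K(I)$ be the set of vertices singled by $u$. It is a
clique, since otherwise we could enlarge $I$ by replacing $u$ with two vertices of $K(I)$. The map
$(I,w)\mapsto I-u+w$ is a bijection from the pairs with $u\in I$ and $w\in K(I)$ to the maximum
independent sets for which $u$ is singled, and for $I-u+w$ the vertex $u$ is singled by $w$. The map
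preserves $I\cap R$ and multiplies probabilities by $\mu(w)/\mu(u)$. By fairness,
\[
\E\bigl(g_ue^X\bigr)
=\E\Bigl(\one_{u\in I}\sum_{w\in K(I)}a(u,w)\frac{\mu(w)}{\mu(u)}e^{X(I-u+w)}\Bigr)
\le(1-\delta)e^\delta\,\E\bigl(\one_{u\in I}e^X\bigr)
\le\E\bigl(\one_{u\in I}e^X\bigr).
\]
Multiplying by $\lambda c(u)$ and summing over $u$ gives $\E(Xe^X)\le0$. Since $e^x\le1+xe^x$ for all
real $x$, we conclude that $\E\,e^X\le1$.
\end{proof}

\begin{proof}[Proof of Main Lemma]
Put $\gamma:=\lambda\delta/2$, and add $N(v)$ to each family $\B_v$. Let $H$ join two vertices when
their distance in $G$ is at most four, so that $\Delta(H)\le\Delta^4$. Put
\[
y_v:=\sum_{B\in\B_v}\exp\bigl(\lambda(c(B)-c_0(B)-\delta\Delta)\bigr).
\]
Painter keeps $y$ safe. At the start
$y_v\le(e^{\gamma\Delta}+1)e^{-2\gamma\Delta}\le\frac1{4\Delta^4}$, so $y$ is safe by Lemma
\ref{lem:safe}(1).

Suppose $y$ is safe before a round with fair bets, and let $y'$ be its value after the random choice
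of $I$ above. Each $y'_u$ is determined by the part of $I$ within distance two of $u$. If
$u\notin N_H[v]$, this part lies in the set $R$ defined for $v$ in Lemma \ref{lem:round}. So that
lemma gives $\E(y'_v\mid(y'_u)_{u\notin N_H[v]})\le y_v$. By Lemma \ref{lem:safe}(2), some choice of
$I$ makes $y'$ safe, and Painter plays it. Thus $y_v<1$ at all times, which proves (a).

For (b), consider the rounds in which $v$ is presented and not colored. Say that $v$ has a neighbor in
$I_0$ in $t_1$ of them. In each of the others, $v$ is not urgent, by the maximality of $I_0$. So $v$
lies in $G_0$ and has a neighbor in $I$. It has exactly one in $s(v)$ rounds, and at least two in,
say, $t_2$ rounds. Each neighbor is colored only once, so $t_1+s(v)+2t_2\le d(v)$. Therefore
\[
t_1+s(v)+t_2\le\tfrac12\bigl(d(v)+s(v)+t_1\bigr).
\]
Finally, $v$ has at least $t_1$ urgent neighbors, so $Ct_1\le c(N(v))\le c_0(N(v))+\delta\Delta$.
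\end{proof}

\section{Reed's bound for online list coloring}

In the proof of \eqref{eq:log}, a vertex bets as though its cliques never shrink. Now we let its bets
grow with its capital. They remain fair if no clique accumulates too much capital, and part (a) of the
Main Lemma ensures this. There may be too many cliques to track one by one, so we group them using the
method of Kleitman and Winston \cite{KW}.

\begin{lem}\label{lem:containers}
Let $r\ge1$ and $d(v)\le\Delta$. There is a family $\B_v$ of at most $(er)^{\Delta/r}$
$r$-near-cliques in $N[v]$ such that every clique containing $v$ lies in a member of $\B_v$.
\end{lem}
\begin{proof}
For $T\subseteq N(v)$, put
\[
U_T:=N[v]\cap\bigcap_{u\in T}N[u]\quad\text{and}\quad B_T:=\{u\in U_T:|U_T\sm N[u]|\le r\}.
\]
Each $B_T$ is an $r$-near-clique. Let $\B_v:=\{B_T:|T|\le\Delta/r\}$. This family has at most
$\sum_{i\le\Delta/r}\binom\Delta i\le(er)^{\Delta/r}$ members.

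Let $K$ be a clique containing $v$. Start with $T=\emptyset$, and while some $u\in K$ has
$|U_T\sm N[u]|>r$, add $u$ to $T$. We have $K\subseteq U_T$ throughout. Each step removes more than
$r$ neighbors of $v$ from $U_T$, so the process stops with $|T|\le\Delta/r$ and $K\subseteq B_T$.
\end{proof}

\begin{thm}\label{thm:near}
For every $\eps>0$ there is $r$ such that, for large $\Delta$, every graph with maximum degree at
most $\Delta$ is online $f$-choosable whenever $f(v)\ge\frac12(d(v)+\omega_r(v))+\eps\Delta$ for
all $v$.
\end{thm}
\begin{proof}
We may assume $\eps\le1$. Put $\eta:=\eps/2$, $\delta:=\eta/6$ and $C:=M:=2/\eta^2$. Take $\gamma$
from the Main Lemma, choose a positive integer $r$ with $\ln(er)/r\le\gamma$, and take the families
$\B_v$ from Lemma \ref{lem:containers}. For large $\Delta$ we have
$\omega_r(v)\le\Delta+1+r\le2\Delta$. Put
\[
c_0(v):=\frac{\Delta}{\omega_r(v)+\eta\Delta}<\frac1\eta<C.
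\]
If $B$ is an $r$-near-clique, then $\omega_r(u)\ge|B|$ for all $u\in B$, and so
\begin{equation}\label{eq:start}
c_0(B)\le\frac{|B|\Delta}{|B|+\eta\Delta}\le\frac{2\Delta}{2+\eta}\le(1-2\delta)\Delta.
\end{equation}

In each round use $\mu(u):=c(u)$ and $a(u,w):=c(u)/\Delta$. These bets are less than $M/\Delta$. We
show by induction that they are fair. If all earlier bets were fair, then (a) holds at the start of
the round. Every clique $K\subseteq N(u)$ lies in a member of $\B_u$, so (a) and \eqref{eq:start} give
$c(K)\le(1-\delta)\Delta$. Hence, for $K\subseteq N_{G_0}(u)$,
\[
\sum_{w\in K}a(u,w)\mu(w)=\frac{c(u)c(K)}{\Delta}\le(1-\delta)\mu(u).
\]

When $v$ is singled, its capital changes from some $c<C$ to $c(1+c/\Delta)$. So $\Delta/c(v)$
decreases by $1/(1+c/\Delta)\ge1/(1+C/\Delta)$. This quantity starts at $\omega_r(v)+\eta\Delta$ and
stays positive while $v$ is uncolored. Thus
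\[
s(v)\le(\omega_r(v)+\eta\Delta)(1+C/\Delta)\le\omega_r(v)+\eta\Delta+3C.
\]
Also $(c_0(N(v))+\delta\Delta)/C\le2\Delta/(\eta C)=\eta\Delta$. By (b), the number of times that $v$
is presented without being colored is at most $\frac12(d(v)+\omega_r(v))+\eta\Delta+\frac32C$. For
large $\Delta$ this is less than $f(v)$.
\end{proof}

\begin{lem}\label{lem:cocktail}
Let $r,t\ge1$. If $G$ has no induced $K_{2*t}$, then $\omega_r(v)\le\omega(v)+2rt$ for all $v$.
\end{lem}
\begin{proof}
Let $B$ be an $r$-near-clique containing $v$, and let $F$ be the complement of $G[B]$. Then
$\Delta(F)\le r$, and a maximal induced matching in $F$ has at most $t-1$ edges. Delete the ends of
these edges and their neighbors in $F$, at most $2r(t-1)$ vertices in all. By maximality, what remains
is a clique in $G$. Deleting its at most $r$ vertices outside $N[v]$ and adding $v$ gives a clique that
contains $v$ and has at least $|B|-2rt$ vertices.
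\end{proof}

\begin{thm}\label{thm:reed}
For every $\eps>0$ there is $\gamma>0$ such that the following holds for large $\Delta$. If
$\Delta(G)\le\Delta$ and $G$ has no induced $K_{2*\lfloor\gamma\Delta\rfloor}$, then $G$ is online
$f$-choosable whenever $f(v)\ge\frac12(d(v)+\omega(v))+\eps\Delta$ for all $v$.
\end{thm}
\begin{proof}
Take $r$ from Theorem \ref{thm:near} applied with $\eps/2$, and put $\gamma:=\eps/(2r)$. By Lemma
\ref{lem:cocktail}, $\omega_r(v)\le\omega(v)+\eps\Delta$. So
$f(v)\ge\frac12(d(v)+\omega_r(v))+\frac\eps2\Delta$.
\end{proof}

\begin{cor}\label{cor:small}
For every $\eps>0$ there is $\gamma>0$ such that, for large $\Delta$, every graph with maximum degree
at most $\Delta$ and $\omega\le\gamma\Delta$ is online $f$-choosable whenever
$f(v)\ge\frac12d(v)+\eps\Delta$ for all $v$.
\end{cor}
\begin{proof}
Take $\gamma'$ from Theorem \ref{thm:reed} applied with $\eps/2$, and put
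$\gamma:=\min\{\gamma'/2,\eps\}$. The theorem applies because $K_t\subseteq K_{2*t}$.
\end{proof}

\section{A bound for all graphs}

The strategy above relies on cliques shrinking in proportion as vertices are colored. This fails in
$K_{2*t}$, where a random half of the vertices contains a clique of size about $\frac34t$. We do not
know whether the hypothesis on $K_{2*t}$ can be dropped from Theorem \ref{thm:reed}. Without it, we
still save a constant fraction of $\Delta-\omega$. The idea is to bet more on those neighbors whose
removal leaves the clique number unchanged.

The \emph{core} of a graph is the intersection of its maximum cliques. We use the following classical
result.

\begin{lem}[Hajnal \cite{Hajnal}]\label{lem:hajnal}
If $P$ is the intersection and $U$ is the union of the maximum cliques of a graph $F$, then
$|P|+|U|\ge2\omega(F)$.
\end{lem}

\begin{lem}\label{lem:core}
Every clique $K$ of a graph $F$ has at most $|F|-\omega(F)$ vertices outside the core.
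\end{lem}
\begin{proof}
With $P$ and $U$ as in Lemma \ref{lem:hajnal}, the set $P\cup(K\cap U)$ is a clique. Hence
\[
|K\sm P|\le(\omega(F)-|P|)+(|F|-|U|)\le|F|-\omega(F).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:all}
Every graph satisfies $\chi_{OL}\le\left(1-\frac1{2e}\right)\Delta+\frac1{2e}\,\omega+o(\Delta)$.
\end{thm}
\begin{proof}
Fix $\delta\in(0,\frac14)$ and let $\Delta$ be large. Take $c_0\equiv1$, $\mu\equiv1$, $C:=e$,
$M:=2/\delta$ and $\B_v:=\emptyset$. Each vertex $u$ keeps a graph $F_u$. Initially $F_u$ is the join
of $G[N(u)]$ with a clique of $\lceil\delta\Delta\rceil$ new vertices. Whenever $u$ is singled by $w$,
we delete $w$ from $F_u$. So $F_u$ always contains the new vertices and all uncolored neighbors of $u$.
While $u$ is uncolored, put
\[
n:=|F_u|,\qquad\tau:=n-\omega(F_u),\qquad h:=1-\ln c(u),\qquad Q:=n+\tau h.
\]
If $u\in V(G_0)$, then $0<h\le1$, and we put $a(u,w):=(1-\delta)\beta(w)$, where
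\[
\beta(w):=\frac1{n-\tau+\tau h}\cdot
\begin{cases}1&\text{if $w$ is in the core of $F_u$,}\\ 1+h&\text{otherwise.}\end{cases}
\]
Since $n-\tau\ge\delta\Delta$, we have $\beta(w)\le M/\Delta$. By Lemma \ref{lem:core}, the sum of
$\beta$ over any clique is at most $1$. So the bets are fair.

Suppose $u$ is singled by $w$, and write $\beta:=\beta(w)$. Then $n$ decreases by one, $\tau$ decreases
by one exactly when $w$ is outside the core, and $h$ decreases by $\ln(1+a(u,w))\le\beta$. So $Q$
decreases by at most
\[
\beta(n-\tau+\tau h)+\tau\beta=\beta Q.
\]
Since $(1+2\delta)(1-\delta)>1$ and $\beta\le M/\Delta$, for large $\Delta$ we have
$(1-\beta)(1+(1-\delta)\beta)^{1+2\delta}\ge1$. Therefore $Q\,c(u)^{1+2\delta}$ never decreases while
$u$ is uncolored.

Let $Q_0$ be the initial value of $Q$, so that $2d(u)-\omega\le Q_0\le3\Delta$. Just before $u$ is
singled we have $0<h\le1$, and so
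\[
ne^h\ge n(1+h)\ge Q\ge Q_0e^{-(1-h)(1+2\delta)}\ge Q_0e^{h-1-2\delta}.
\]
Thus $n\ge Q_0e^{-1-2\delta}$ at that moment. As $n$ starts at $d(u)+\lceil\delta\Delta\rceil$ and
decreases by one each time $u$ is singled,
\[
s(u)\le d(u)-\frac{2d(u)-\omega}{e}+O(\delta\Delta).
\]
By (b), the number of times that $u$ is presented without being colored is at most
\[
\frac12\Bigl(d(u)+s(u)+\frac{(1+\delta)\Delta}{e}\Bigr)
\le\Bigl(1-\frac1e\Bigr)d(u)+\frac{\Delta+\omega}{2e}+O(\delta\Delta).
\]
Since $d(u)\le\Delta$ and $\delta$ can be arbitrarily small, the theorem follows.
\end{proof}

\section{Critical graphs with small cliques}

A graph is \emph{online $k$-list-critical} if it is not online $(k-1)$-choosable but all its proper
subgraphs are. Rabern \cite{Rabern} showed that such a graph, if not complete, has average degree at
least $k-1+(2-o(1))/k$. When cliques are small, our local bounds improve the leading term. We use the
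following lemma in the form stated in \cite{KR}.

\begin{lem}[Schauz \cite{Schauz}]\label{lem:cut}
Let $H$ be an induced subgraph of $G$, and put $f_H(v):=f(v)+d_H(v)-d_G(v)$. If $G-H$ is online
$f$-choosable and $H$ is online $f_H$-choosable, then $G$ is online $f$-choosable.
\end{lem}

\begin{cor}
For every $\eps>0$ there is $\gamma>0$ such that, for large $k$, every online $k$-list-critical graph
$G$ with $\omega(G)\le\gamma k$ has average degree at least $\frac43(1-\eps)k$.
\end{cor}
\begin{proof}
Take $\gamma$ from Corollary \ref{cor:small} applied with $\eps/4$. We claim that every nonempty
induced subgraph $H$ of $G$ has a vertex $v$ with
\begin{equation}\label{eq:peel}
d_G(v)-\tfrac12d_H(v)>(1-\eps)k.
\end{equation}
Otherwise $\Delta(H)\le2k$, and $k-1+d_H(v)-d_G(v)\ge\frac12d_H(v)+\eps k-1$ for all $v\in V(H)$. Then
Corollary \ref{cor:small} with $\Delta=2k$ and Lemma \ref{lem:cut} show that $G$ is online
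$(k-1)$-choosable, a contradiction.

Starting from $H=G$, repeatedly delete a vertex satisfying \eqref{eq:peel}, and add up these
inequalities. Each edge contributes $\frac12$ at the end deleted first and $1$ at the other end. Hence
$\frac32\|G\|>(1-\eps)k|G|$.
\end{proof}

\end{document}
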